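# A sharp Noether inequality for canonically fibred varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the volume of a variety of general type from below in terms of its geometric genus and one invariant of the fibre of its canonical map. The inequality holds in every dimension, and it is sharp whenever the canonical image has dimension at least two. When the fibres are surfaces, we determine the least value of this invariant and obtain the optimal Noether inequality in infinitely many dimensions.

## 1. Introduction

Noether's inequality $K^2\ge 2p_g-4$ is the lower boundary of the geography of surfaces of general type. Its analogue for threefolds is $\operatorname{Vol}(X)\ge\frac43p_g(X)-\frac{10}3$ [CCJ, CHJ]. In dimension $n$, some inequality $\operatorname{Vol}(X)\ge a_np_g(X)-b_n$ with $a_n>0$ holds [CJ], but $a_n$ must be doubly exponentially small [ETW].

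A finer picture appears when one fixes the *canonical dimension* $d$, that is, the dimension of the image of $\varphi_{|K_X|}$. For $d=n$, Kobayashi [Kob] proved $\operatorname{Vol}(X)\ge2(p_g(X)-n)$. For $2\le d<n$, J. A. Chen and Lai [CL] constructed varieties of small slope $\operatorname{Vol}/p_g$. They asked whether
$$\operatorname{Vol}(X)\ge\frac{n+1}{n}p_g(X)-\frac{n^2+1}{n}\tag{1.1}$$
holds for Gorenstein minimal varieties with $d=n-1$. Lower bounds for the volume when $d=n-1$ or $n-2$ were obtained in [CJL], and the least volume for $d=n-1$ was found in [CEW].

**Question 1.1.** What is the Noether inequality for $n$-folds of canonical dimension $d$?

We give an answer in terms of the following invariant. We work over $\mathbb C$. Let $F$ be a smooth projective $k$-fold of general type with a holomorphic $k$-form $\omega\ne0$. Blow up $F$ so that $\operatorname{div}(\omega)$ has simple normal crossing support, and put
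$$w(F,\omega)=\operatorname{Vol}\big(K_F+\operatorname{div}(\omega)_{\rm red}\big).$$
We call this the *logarithmic volume* of $(F,\omega)$.

Suppose that $1\le d<n$. Resolve the canonical map of $X$, and let $F$ be a very general fibre of its Stein factorization. The canonical forms of $X$ induce a single form $\omega$ on $F$, up to a scalar. We write $w(X)=w(F,\omega)$.

**Theorem A.** *Let $X$ be a smooth projective $n$-fold of general type with canonical dimension $d$, where $1\le d<n$. Put $k=n-d$. Then*
$$\operatorname{Vol}(X)\ \ge\ \frac{w(X)}{(d+1)^{k+1}}\Big((n+1)\big(p_g(X)-d\big)-2k\Big).$$
*If equality holds, then the canonical image is a variety of minimal degree and the general fibre of the canonical map is irreducible.*

No assumption is made on the singularities of a minimal model or on the size of $p_g$. For $n=3$ and $d=2$ we have $w(X)\ge3$, and the theorem recovers the line $\frac43p_g-\frac{10}3$. For $d=n-1$, the bound is the right side of (1.1) multiplied by $w(X)/n$.

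**Example B.** *For every pair $(n,d)$ with $2\le d<n$, there are $n$-folds of general type with canonical dimension $d$ and arbitrarily large $p_g$ for which equality holds in Theorem A.*

Let $w_k$ be the infimum of $w(F,\omega)$ in dimension $k$. It is positive, and $w_1=3$. We prove that $w_2=\frac{121}{70}$ (Proposition 3.1). Let $a(n,d)$ be the lower limit of $\operatorname{Vol}(X)/p_g(X)$ as $p_g(X)\to\infty$, over $n$-folds of general type with canonical dimension $d$.

**Corollary 1.2.** *Let $X$ be a smooth projective $n$-fold of general type, $n\ge3$, with canonical dimension $d$.*

*(a) If $d=n-1$, then*
$$\operatorname{Vol}(X)\ge\frac{3}{n^2}\Big((n+1)p_g(X)-(n^2+1)\Big).$$
*When $3\mid n$, equality occurs for arbitrarily large $p_g$.*

*(b) If $d=n-2$, then*
$$\operatorname{Vol}(X)\ge\frac{121}{70(n-1)^3}\Big((n+1)p_g(X)-(n^2-n+2)\Big).$$
*When $n\equiv1\pmod{11}$, equality occurs for arbitrarily large $p_g$.*

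*(c) For every fixed $k\ge1$, the optimal slope $a(n,n-k)$ has order $n^{-k}$. More precisely,*
$$w_k\le\liminf_{n\to\infty}n^ka(n,n-k)\le\limsup_{n\to\infty}n^ka(n,n-k)\le2\left(\tfrac32\right)^k.$$
*For $k=1,2$, the limit exists and equals $3$ and $\frac{121}{70}$ respectively.*

By comparison, for fixed $k$ the slopes of the examples in [CL] tend to $2^{1-k}$.

The proof of Theorem A counts pluricanonical forms by weak positivity, as in Kawamata's product formula [Ka]. That formula requires a base of general type, whereas the canonical image is typically rational. We therefore use logarithmic weak positivity, and sort functions on the fibre by the order of their poles along $\operatorname{div}(\omega)$. A function of order $j$ costs only $j$ copies of $K_Z$ on the base $Z$. Summing over $j$ gives an integral bound (Proposition 4.2), which is exact on our examples.

Section 2 estimates this integral on the base, and Section 3 studies the invariant $w$. We prove Theorem A in Section 4, and Example B and Corollary 1.2 in Section 5. Section 6 lists what remains open.

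## 2. Adjoint divisors on polarized varieties

For volumes of $\mathbb R$-divisors and their continuity, see [L, §2.2]. Fix $d,k\ge1$ and put $n=d+k$. Let $Z$ be a smooth projective $d$-fold and $H$ a free and big divisor on it. Define
$$I(Z,H)=\frac{n!}{(k-1)!\,d!}\int_0^{1/2}t^{k-1}\operatorname{Vol}\big((1-t)H+tK_Z\big)\,dt.$$
This number does not change if we blow up $Z$ and pull back $H$.

**Proposition 2.1.** *With $\delta=H^d$, we have*
$$I(Z,H)\ge\frac{(n+1)\delta-2k}{(d+1)^{k+1}}.$$

*Proof.* Suppose first that $\delta=1$. Then $|H|$ defines a birational morphism onto $\mathbb P^d$, so $K_Z+(d+1)H$ is effective. The volume in the integrand is thus at least $(1-(d+2)t)^d$ for $t\le1/(d+2)$. Integrating and using Bernoulli's inequality gives
$$I(Z,H)\ge\frac1{(d+2)^k}\ge\frac{d+1-k}{(d+1)^{k+1}},$$
which is the assertion.

Suppose that $\delta\ge2$. Cutting by general members of $|H|$ gives smooth irreducible varieties $Z=Z_d\supset\dots\supset Z_1=C$. By Kawamata–Viehweg vanishing, the maps
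$$H^0(Z_i,K_{Z_i}+iH)\longrightarrow H^0\big(Z_{i-1},K_{Z_{i-1}}+(i-1)H\big),\qquad 2\le i\le d,$$
are surjective. Hence $H^0(Z,K_Z+dH)$ surjects onto $H^0(C,K_C+H)$, which has dimension $g(C)-1+\delta\ge\delta-1>0$.

After blowing up $Z$ and choosing $C$ again, we may assume that the moving part $M$ of $|K_Z+dH|$ is free. Then $h^0(C,M|_C)\ge\delta-1$, so
$$M\cdot H^{d-1}\ge\delta-2.$$

Put $t=s/(d+1)$ with $0\le s\le1$. Then $t\le\frac12$, and
$$(1-t)H+tK_Z=(1-s)H+\frac s{d+1}(K_Z+dH).$$
Since $H$ and $M$ are nef, the volume of this divisor is at least
$$\Big((1-s)H+\frac{s}{d+1}M\Big)^d\ge(1-s)^d\delta+ds(1-s)^{d-1}\frac{\delta-2}{d+1}.$$
Using $\int_0^1s^a(1-s)^b\,ds=a!\,b!/(a+b+1)!$, we obtain
$$I(Z,H)\ge\frac1{(d+1)^k}\Big(\delta+\frac{k(\delta-2)}{d+1}\Big)=\frac{(n+1)\delta-2k}{(d+1)^{k+1}}.\qquad\square$$

## 3. Logarithmic volumes of canonical forms

Under a further log resolution, every exceptional divisor occurs in $\operatorname{div}(\omega)$. So $K_F+\operatorname{div}(\omega)_{\rm red}$ is replaced by its pull-back plus an effective exceptional divisor, and $w(F,\omega)$ is a birational invariant. Clearly
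$$\operatorname{Vol}(F)\le w(F,\omega)\le2^k\operatorname{Vol}(F).\tag{3.1}$$
Volumes of $k$-folds of general type are bounded away from zero [HM, T], so $w_k>0$.

On a curve of genus $g$, the number $w$ is $2g-2$ plus the number of distinct zeros of $\omega$. Hence $w_1=3$.

The surface case depends on singular canonical curves on surfaces with $K^2=1$. Such curves also play a central role in [CCZ].

**Proposition 3.1.** *We have $w_2=\frac{121}{70}$. The minimum is attained by a smooth projective model of $z^2=1+y_1^5+y_2^7$, with $\omega=dy_1\wedge dy_2/z$.*

*Proof.* Let $S$ be the canonical model of a surface $F$ of general type, let $C\subset S$ be the divisor of $\omega$, and write $w=w(F,\omega)$. Since $\frac{121}{70}<\frac74$, by (3.1) we may assume that $K_S^2=1$.

As $K_S$ is ample and Cartier, $C$ is an integral Gorenstein curve of arithmetic genus $2$. Its canonical system makes it a double cover of $\mathbb P^1$. Thus its singular points $p$ have type $A_{\mu_p}$, and their $\delta$-invariants add up to at most $2$. Consequently either $\sum(\mu_p-1)\le2$, or $C$ has exactly one singular point, of type $A_4$.

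**Step 1: reduction to type $A_4$.** Let $\pi\colon S'\to S$ be the log canonical modification of $(S,C)$ [Kol, §1.4]. Write $C'$ for the strict transform of $C$ and $E_i$ for the exceptional curves. Then $(S',C'+\sum E_i)$ is log canonical, the divisor $P=K_{S'}+C'+\sum E_i$ is $\pi$-ample, and $w=\operatorname{Vol}(P)$. By Zariski decomposition, $w\ge P^2$.

Write $\pi^*C=C'+\sum m_iE_i$. Let $\alpha_i$ be the log discrepancy of $E_i$ over $S$, and let $c\in(0,1]$ be the log canonical threshold of $(S,C)$. Then $\alpha_i\ge cm_i$ and
$$P=\pi^*(K_S+C)-\sum(m_i-\alpha_i)E_i.$$
Since $P\cdot\pi^*C=2$, it follows that
$$P^2=4-\sum(m_i-\alpha_i)P\cdot E_i\ \ge\ 4-(1-c)(2-P\cdot C').$$

At any point of $C'$ above a singular point of $C$, the boundary $C'+\sum E_i$ is singular. Indeed, either an exceptional curve passes through the point, or $\pi$ is an isomorphism there. By adjunction for log canonical surfaces [Kol, §§3.3, 4.1], the different on the normalization of $C'$ has coefficient one at all such points. If $C$ has $r_p$ branches at $p$ and geometric genus $g$, the formula $\mu_p=2\delta_p-r_p+1$ gives
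$$P\cdot C'\ge2g-2+\sum r_p=2-\sum(\mu_p-1).$$
Therefore $w\ge4-(1-c)\sum(\mu_p-1)$. This is at least $2$ unless $C$ has a point $p$ of type $A_4$. In that case
$$w\ge1+3c.\tag{3.2}$$

**Step 2: reduction to types $E_7$ and $E_8$.** A local equation $x$ of $C$ presents $(S,p)$ as a deformation of the $A_4$ curve. So $S$ is locally
$$z^2=G(x,y)=y^5+a_2(x)y^3+a_3(x)y^2+a_4(x)y+a_5(x),\qquad a_i(0)=0.$$
The surface is smooth or Du Val, so $G$ has multiplicity at most $3$. This means that
$$\operatorname{ord}a_3=1,\quad\text{or}\quad\operatorname{ord}a_4\le2,\quad\text{or}\quad\operatorname{ord}a_5\le3.\tag{3.3}$$

Put $s=\min_i(\operatorname{ord}a_i)/i$, and let $G_0$ be the leading form of $G$ for the weights $(1,s)$ on $(x,y)$. If $s>\frac12$, then (3.3) forces $s=\frac35$ and $G_0=y^5+\alpha x^3$ with $\alpha\neq0$. Thus $(S,p)$ has type $E_8$.

Suppose that $s\le\frac12$. The denominator $q$ of $s$ is at least $2$, and the $q$-th roots of unity permute the nonzero roots of $G_0(1,y)$ freely. These roots therefore have multiplicity at most $2$. The root $0$ can have multiplicity at least $3$ only if $G_0=y^5+\alpha xy^3$ and $s=\frac12$. In that case $\operatorname{ord}a_3\ge2$ and $\operatorname{ord}a_4\ge3$, so (3.3) gives $\operatorname{ord}a_5=3$. Thus $(S,p)$ has type $E_7$.

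In all other cases, the quasi-homogeneous pair
$$\big(\mathbb C^2,\tfrac12\operatorname{div}G_0+\tfrac14\operatorname{div}x\big)$$
is log canonical away from the origin. Its log discrepancy for the weights $(1,s)$ is $\frac34-\frac32s\ge0$, so it is log canonical everywhere. By semicontinuity, the same holds near the origin with $G$ in place of $G_0$. Hence $c\ge\frac14$, and (3.2) gives $w\ge\frac74$.

**Step 3: the two remaining cases.** On the minimal resolution of $S$, write $\operatorname{div}(\omega)=\widetilde C+Y$, where $Y\ne0$ is supported on the $(-2)$-curves over $p$. We now denote these curves by $E_i$, in Bourbaki's numbering. Adjunction gives
$$\widetilde C^2=2p_a(\widetilde C)-3,\qquad -Y^2=1-\widetilde C^2\in\{2,4\}.$$
Since $-Y\cdot E_i=\widetilde C\cdot E_i\ge0$, the cycle $Y$ is a dominant vector of norm $2$ or $4$ in the root lattice.

Each of the lattices $E_7$ and $E_8$ has exactly one dominant vector of each of these norms, and it is a fundamental weight. So $\widetilde C$ meets $\sum E_i$ transversally at one point. It is therefore smooth and rational, with $\widetilde C^2=-3$ and $-Y^2=4$. The vectors of norm $4$ are
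$$\varpi_6=(2,3,4,6,5,4,2)\ \text{ in }E_7,\qquad\varpi_1=(4,5,7,10,8,6,4,2)\ \text{ in }E_8.$$
Thus $D=\widetilde C+\sum E_i$ is a simple normal crossing tree, with $\widetilde C$ attached to $E_6$ or $E_1$ respectively.

Let $N$ be the $\mathbb Q$-divisor on the maximal twigs of $D$ such that $Q=K+D-N$ has degree zero on every component of a twig. Its coefficients lie in $(0,1)$. On a twig of determinant $\Delta$, the component meeting the branch curve has coefficient $1/\Delta$. Taking $K=\widetilde C+Y$, we see that $Q$ is effective and supported on $D$.

* In type $E_7$, each of the curves $E_4$ and $E_6$ carries twigs of determinants $2$ and $3$. So $Q\cdot E_4=Q\cdot E_6=\frac16$.
* In type $E_8$, the curve $E_4$ carries twigs of determinants $2,5,7$. So $Q\cdot E_4=1-\frac12-\frac15-\frac17=\frac{11}{70}$.

In both cases $Q$ has degree zero on all other components of $D$. Hence $Q$ is nef, and it is the positive part of $K+D$. We get
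$$w=Q^2=\frac{7+5}6=2\ \text{ in type }E_7,\qquad w=Q^2=11\cdot\frac{11}{70}\ \text{ in type }E_8.$$

Finally, consider
$$S=\{z^2=y^5+u^7x^3+x^{10}\}\subset\mathbb P(1,1,2,5),$$
with coordinates $x,u,y,z$. Its only singularity is an $E_8$ point, and $K_S=\mathcal O(1)$ has square one. The canonical curve $x=0$ has an $A_4$ point there, so $w=\frac{121}{70}$. Setting $x=1$ gives the surface and the form in the statement. $\square$

For $\mathbf p=(p_1,\dots,p_k)$, let $F_{\mathbf p}$ be a smooth projective model of $z^2=1+\sum y_i^{p_i}$. Put
$$\omega_{\mathbf p}=\frac{dy_1\wedge\dots\wedge dy_k}{z},\qquad\gamma=\frac12-\sum\frac1{p_i}.$$

**Lemma 3.2.** *Suppose that $\mathbf p=(5,7)$, or that $\mathbf p=(a,\dots,a)$ with $a\ge2k+3$. Then $F_{\mathbf p}$ is of general type, $\omega_{\mathbf p}$ is holomorphic, and*
$$w(F_{\mathbf p},\omega_{\mathbf p})=2\gamma^k\prod p_i.$$

*Proof.* The first case is Proposition 3.1. In the second, let $B\subset\mathbb P^k$ be the Fermat hypersurface of degree $a$ and $H_\infty$ the hyperplane at infinity. A model of $F_{\mathbf p}$ is the double cover $\tau\colon V\to\mathbb P^k$ branched along $B$ if $a$ is even, and along $B+H_\infty$ if $a$ is odd. It has canonical singularities, and
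$$\operatorname{div}(\omega_{\mathbf p})=\big(\lceil a/2\rceil-k-1\big)\tau^*H_\infty$$
is effective and ample. So on a resolution, $\omega_{\mathbf p}$ vanishes along every divisor over $H_\infty$.

With $D=(\tau^*H_\infty)_{\rm red}$, we have $K_V+D=\tau^*(K_{\mathbb P^k}+\frac12B+H_\infty)$. Hence $(V,D)$ is log canonical, and $w=(K_V+D)^k=2(a/2-k)^k$. $\square$

## 4. Proof of Theorem A

We use the logarithmic form of Viehweg's weak positivity theorem.

**Theorem 4.1** ([Ca, Theorem 4.13], [F, Theorem 1.1]). *Let $f\colon X\to Z$ be a surjective morphism of smooth projective varieties, and let $D$ be a reduced simple normal crossing divisor on $X$. For $j\ge1$, the sheaf $\mathcal E=f_*\mathcal O_X(j(K_{X/Z}+D))$ is weakly positive. That is, for every ample $A$ and every integer $\alpha>0$, there is an integer $\beta>0$ such that $(\operatorname{Sym}^{\alpha\beta}\mathcal E)^{\vee\vee}\otimes\mathcal O_Z(\beta A)$ is generically generated by global sections.*

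Let $X_0$ be a smooth projective $n$-fold of canonical dimension $d$, with $1\le d<n$. We choose a birational morphism $X\to X_0$ and a fibration $f\colon X\to Z$, with $X$ and $Z$ smooth and projective, such that:

1. $|K_X|=f^*|H|+R$, where $H$ is free and big on $Z$ and $R$ is the fixed part;
2. every prime divisor of $X$ whose image has codimension at least two in $Z$ is exceptional over $X_0$;
3. $D=R_{\rm red}$ has simple normal crossings.

To obtain (1), resolve the canonical map and take its Stein factorization. Flattening then gives (2), by [V, Lemma 7.3]. Further blow-ups of $X$ preserve both conditions and give (3).

For a very general fibre $F$ we have $R|_F=\operatorname{div}(\omega)$, so $w:=w(X_0)=\operatorname{Vol}(K_F+D|_F)$.

**Proposition 4.2.** *If $F$ is of general type, then $\operatorname{Vol}(X_0)\ge w\cdot I(Z,H)$.*

*Proof.* Fix the representative $K_X=f^*H+R$, and put $\Lambda=H-K_Z$. Then
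$$K_{X/Z}+D=R+D+f^*\Lambda.$$
Let $V_j\subset\mathbb C(X)$ be the space of functions $u$ such that $\operatorname{div}(u)+j(R+D)\ge0$ on the generic fibre. The $V_j$ form an increasing sequence of $\mathbb C(Z)$-vector spaces. Put $r_j=\dim V_j$.

For small rational $\eta>0$, the pair $(X,D-\eta(R+D))$ is klt, and its log canonical divisor is $\mathbb Q$-linearly equivalent over $Z$ to $(1-\eta)(K_X+D)$. This divisor is $f$-big. By [BCHM, Theorem 1.2], the algebra $\bigoplus V_j$ is therefore finitely generated.

Choose $N_0$ such that each $V_{iN_0}$ is spanned by products of $i$ elements of $V_{N_0}$. For large multiples $j$ of $N_0$, the number $r_j$ is a polynomial in $j$ with leading term $wj^k/k!$.

**Step 1: functions with controlled poles.** Fix an ample divisor $A$ on $Z$ and an integer $\alpha>0$. Apply Theorem 4.1 with $j=N_0$ to obtain $\mathcal E$ and $\beta$. Put
$$N=\alpha\beta N_0,\qquad\varepsilon=\frac1{\alpha N_0}.$$
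Let $Z^\circ$ be the locus where $\mathcal E$ is locally free. Its complement has codimension at least two.

The multiplication map $\operatorname{Sym}^{\alpha\beta}V_{N_0}\to V_N$ is surjective. Hence, for $j=N$, the space $V_j$ is spanned over $\mathbb C(Z)$ by functions $u$ satisfying
$$\operatorname{div}(u)+j\big(R+D+f^*(\Lambda+\varepsilon A)\big)\ge0\quad\text{on }f^{-1}(Z^\circ).\tag{4.1}$$
Taking products gives the same statement for every $j=iN$. We can therefore choose bases $B_i$ of $V_{iN}$, with $B_0\subset B_1\subset\cdots$, such that every element of $B_i\setminus B_{i-1}$ satisfies (4.1) with $j=iN$.

**Step 2: pluricanonical forms.** Let $j=iN\le m/2$, let $u\in B_i\setminus B_{i-1}$, and let
$$\phi\in H^0\big(Z,mH-j(\Lambda+\varepsilon A)\big).$$
Since $D\le R$, on $f^{-1}(Z^\circ)$ we have
$$\operatorname{div}(\phi u)+mK_X\ge mR-j(R+D)\ge0.$$
By condition (2), $\phi u$ defines an $m$-canonical form on $X_0$ which is regular in codimension one, hence everywhere. The functions $u$ are linearly independent over $\mathbb C(Z)$, so
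$$h^0(X_0,mK_{X_0})\ge\sum_{1\le i\le m/(2N)}(r_{iN}-r_{(i-1)N})\;h^0\big(Z,mH-iN(\Lambda+\varepsilon A)\big).\tag{4.2}$$

**Step 3: passing to the limit.** If $L_m$ are integral divisors on $Z$ and $L_m/m\to L$ numerically, then
$$\liminf_{m\to\infty}\frac{h^0(Z,L_m)}{m^d/d!}\ge\operatorname{Vol}(L).\tag{4.3}$$
Indeed, we may assume that $L$ is big. Take a big $\mathbb Q$-divisor $L'$ near $L$ with $L-L'$ ample, and take $q$ with $qL'$ integral. Then $L_m-q\lfloor m/q\rfloor L'$ has a nonzero section for $m\gg0$. So the left side of (4.3) is at least $\operatorname{Vol}(L')$, and we let $L'\to L$.

For fixed $t\in(0,\frac12)$ and $i=\lceil tm/N\rceil$, we have
$$r_{iN}-r_{(i-1)N}\sim\frac{wN(tm)^{k-1}}{(k-1)!}\qquad(m\to\infty).$$
Multiply (4.2) by $n!/m^n$, and regard the sum as the integral of a step function with steps of length $N/m$. Fatou's lemma and (4.3) give
$$\operatorname{Vol}(X_0)\ge\frac{n!\,w}{(k-1)!\,d!}\int_0^{1/2}t^{k-1}\operatorname{Vol}\big(H-t(\Lambda+\varepsilon A)\big)\,dt.$$
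Now let $\alpha\to\infty$, so that $\varepsilon\to0$. Since $H-t\Lambda=(1-t)H+tK_Z$, the proposition follows. $\square$

*Proof of Theorem A.* As $X$ is of general type, so is $F$. Propositions 2.1 and 4.2 give
$$\operatorname{Vol}(X)\ge\frac{w(X)}{(d+1)^{k+1}}\big((n+1)H^d-2k\big).\tag{4.4}$$
The canonical image $\Sigma\subset\mathbb P^{p_g(X)-1}$ is nondegenerate, so
$$H^d=\deg(Z\to\Sigma)\cdot\deg\Sigma\ge\deg\Sigma\ge p_g(X)-d.$$
This proves the inequality. Equality forces $\deg(Z\to\Sigma)=1$ and $\deg\Sigma=p_g(X)-d$. $\square$

**Remark 4.3.** Inequality (4.4) only requires $F$ to be of general type. When its right side is positive, it shows that $X$ is of general type.

## 5. Construction of Example B

Like those of [Kob] and [CL], our examples are double covers of toric varieties fibred over $\mathbb P^1$. Their fibres over $\mathbb P^1$ are weighted hypersurfaces with many variables of weight one, as in [CJL] and [CEW].

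Fix $d\ge2$ and $k\ge1$, and put $n=d+k$. Take $\mathbf p$ as in Lemma 3.2, and write $w=w(F_{\mathbf p},\omega_{\mathbf p})$. Let $m$ be an even common multiple of the $p_i$ such that
$$a_i:=\frac m{p_i}\ge2,\qquad 3\le c:=\gamma m=\frac m2-\sum a_i\le d+1.$$
For an integer $b\ge2$, put
$$r=d+1-c,\qquad e=cb-2.$$
Then $0\le r<d$ and $e>b$.

Let
$$T=\big((\mathbb C^2\setminus0)\times(\mathbb C^{d+k}\setminus0)\big)/(\mathbb C^*)^2$$
be the toric $n$-fold with the following homogeneous coordinates:

| coordinate | $t_0,t_1$ | $x_1,\dots,x_d$ | $y_i\ \ (1\le i\le k)$ |
|---|---|---|---|
| class | $\Phi$ | $\xi$ | $a_i(\xi+b\Phi)$ |

It is a $\mathbb P(1^d,a_1,\dots,a_k)$-bundle over $\mathbb P^1$. Its nef cone is spanned by $\Phi$ and $\xi+b\Phi$. The torus acts freely outside the locus $x=0$, which has codimension $d\ge2$.

Let $g(x)$ be a general form of degree $2r$. Let $q(t,x)$ be a general form of degree $mb$ in $t$ and degree $m$ in $x$. We define a double cover $\tau\colon\overline X\to T$ by
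$$z^2=gh,\qquad h=\sum y_i^{p_i}+q(t,x),$$
where $z$ has class $L=\frac m2(\xi+b\Phi)+r\xi$. Let $X$ be a resolution of $\overline X$.

**Proposition 5.1.** *The variety $X$ has the following properties.*

*(a) We have $p_g(X)=d(e+1)$, and the canonical image is $\mathbb P^1\times\mathbb P^{d-1}$, embedded by $\mathcal O(e,1)$.*

*(b) It is of general type, and $w(X)=w$.*

*(c) We have $\operatorname{Vol}(X)\le w(ne-kb)/c^k$.*

*(d) If $c=d+1$, then equality holds in Theorem A.*

*Proof.* We first check that $(T,\frac12\operatorname{div}(gh))$ is klt. It suffices to do so before taking the torus quotient. Where $x\ne0$, the divisor of $gh$ has simple normal crossings by Bertini's theorem. At a point with $x=0$, either $h\neq0$, or $x_1,\dots,x_d,h$ are part of a local coordinate system. So it is enough that $(\mathbb C^d,\frac12\operatorname{div}g)$ is klt. This follows from $r<d$ by blowing up the origin.

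Thus $\overline X$ is klt, and in particular it has rational singularities. Its canonical divisor is
$$K_{\overline X}=\tau^*(K_T+L)=\tau^*\big(-2\Phi+(r-d)\xi+c(\xi+b\Phi)\big)=\tau^*(\xi+e\Phi),$$
which is ample.

We have $H^0(X,K_X)=H^0(T,K_T)\oplus H^0(T,\xi+e\Phi)$, and the first summand is zero. Since $a_i\ge2$, the second has the basis $x_jt_0^it_1^{e-i}$, with $1\le j\le d$ and $0\le i\le e$. This proves (a).

The canonical map is given by $(t,x)$. On the chart $t_0=x_1=1$, its general fibre is $z^2=g_0(\sum y_i^{p_i}+q_0)$, with nonzero constants $g_0,q_0$. The induced form is a multiple of $dy_1\wedge\dots\wedge dy_k/z$. After rescaling the coordinates, this is $(F_{\mathbf p},\omega_{\mathbf p})$. Since $H^d=de\ge2$, Lemma 3.2 and Remark 4.3 give (b).

On $T$ we have
$$\Phi^2=0,\qquad\xi^{n-1}\Phi=\frac1{\prod a_i},\qquad\xi^d(\xi+b\Phi)^k=0.$$
Hence $\xi^n=-kb/\prod a_i$. Also $2/\prod a_i=w/c^k$ by Lemma 3.2. Pluricanonical forms on $X$ push forward to $\overline X$, so
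$$\operatorname{Vol}(X)\le K_{\overline X}^n=2(\xi+e\Phi)^n=\frac w{c^k}(ne-kb).$$
This proves (c).

If $c=d+1$, then $b=(e+2)/(d+1)$. Since $n(d+1)-k=(n+1)d$, the upper bound in (c) becomes
$$\frac w{(d+1)^{k+1}}\big((n+1)de-2k\big).$$
As $de=p_g(X)-d$, this is also the lower bound of Theorem A. This proves (d). $\square$

**Example 5.2 (= Example B).** Given $2\le d<n$, take
$$a=d+1+2k,\qquad\mathbf p=(a,\dots,a),\qquad m=2a.$$
Then $a\ge2k+3$, $a_i=2$ and $c=d+1$. By Proposition 5.1, equality holds in Theorem A for every $b\ge2$, and $p_g(X)\to\infty$ as $b\to\infty$. Explicitly,
$$\operatorname{Vol}(X)=\frac{(n+1)(p_g(X)-d)-2k}{2^{k-1}(d+1)}.$$
These are the same lines as those containing the two series of examples in [CL].

*Proof of Corollary 1.2.* All the lower bounds follow from Theorem A, together with $w_1=3$ and Proposition 3.1. For the other direction, letting $b\to\infty$ in Proposition 5.1 gives
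$$a(n,d)\le\frac{nw}{dc^k}.\tag{5.1}$$

First take $\mathbf p=(2k+3,\dots,2k+3)$ and $m=2\lambda(2k+3)$, where $\lambda=\lfloor(d+1)/3\rfloor$. Then $c=3\lambda$ and $w=2(3/2)^k$. For fixed $k$ we have $c/n\to1$, so (5.1) gives the upper bound in (c). For $k=1$ we have $w=3$, and $c=d+1$ when $3\mid n$. This completes (a) and the limit for $k=1$.

For $k=2$ and $d\ge10$, take $\mathbf p=(5,7)$ and $m=70\lambda$, where $\lambda=\lfloor(d+1)/11\rfloor$. Then $c=11\lambda$ and $w=\frac{121}{70}$. Now (5.1) gives the limit for $k=2$. When $n\equiv1\pmod{11}$ we have $c=d+1$, and Proposition 5.1(d) completes (b). $\square$

## 6. Related problems

For $k\ge3$, Theorem A is sharp in terms of $w(X)$, but we have determined the absolute slope $a(n,n-k)$ only up to a factor depending on $k$. Bie, Du and Yu [BDY] show that threefolds of general type with $p_g>0$ have volume at least $\frac1{30}$. By (3.1), this gives $w_3\ge\frac1{30}$, and hence an explicit inequality for $d=n-3$.

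**Question 6.1.** What is $w_3$? Does $n^ka(n,n-k)$ converge to $w_k$ for every $k$?

Our construction uses the special equations of the extremal curve and surface. We do not know whether extremal $k$-folds can always be placed in similar families.

We do not claim that Theorem A is sharp for $d=1$, or that the bounds in Corollary 1.2(a) and (b) are attained outside the stated congruence classes.

**Question 6.2.** What is $a(n,n-2)$ when $n\not\equiv1\pmod{11}$?

Chen and Lai asked whether varieties with equality in (1.1) are double covers resembling their examples. Theorem A identifies the canonical image in its own equality case, which suggests a broader question.

**Question 6.3.** Suppose that equality holds in Theorem A and that $p_g(X)$ is large. Are the boundaries of the log canonical models of the general pairs $(F,\operatorname{div}(\omega)_{\rm red})$ all isomorphic?
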